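\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\LL}{\mathcal{L}}

\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Thm}{Theorem}

\begin{document}

\title[Projective structures on Mumford curves]{A Riemann Existence Theorem for Projective Structures on Mumford Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which representations of a free group in $\PGL_2(\Cp)$ are monodromies of projective structures on Mumford curves. In genus at least three they are exactly the non-elementary ones, as in the theorem of Gallo, Kapovich and Marden. In genus two the answer is different, and is given by a condition on traces. Applications concern monodromy groups and unstable flat bundles.
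\end{abstract}

\maketitle

\section{Introduction}

Riemann's Existence Theorem (RET) produces compact Riemann surfaces from prescribed finite monodromy. The corresponding problem for infinite groups of M\"obius transformations goes back to Poincar\'e and was solved by Gallo, Kapovich and Marden \cite{GKM}. A representation in $\PSL_2(\mathbb{C})$ of a closed surface group of genus at least two is the monodromy of a projective structure, for some complex structure on the surface, if and only if it is non-elementary and lifts to $\SL_2(\mathbb{C})$.

\smallskip
For Mumford curves, existence theorems with finite monodromy were given by Kato \cite{Kato} and Bradley \cite{Bradley}. They start from a group acting discontinuously on the $p$-adic projective line, and the projective structure which they provide is the uniformising one. It is also such structures that underlie Andr\'e's $p$-adic triangle groups \cite{Andre}. This article solves the existence problem without any assumption of discreteness or faithfulness. In genus $g\ge3$, a representation of the free group $F_g$ is the monodromy of a projective structure on a Mumford curve if and only if it is non-elementary (Theorem~\ref{RET}). The result extends to the Mumford orbifolds which belong to free products of $F_g$ with finite groups.

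\smallskip
In genus two the complex statement fails. Besides the Schottky representations, exactly those occur for which some basis $a,b$ satisfies $1<|\tr b|^2<|\tr[a,b]|$ (Theorem~\ref{genustwo}). Neither answer depends on $p$, although developing maps may be wild on the skeleton.

\smallskip
All obstructions come from one formula for the degree of an equivariant map, which we deduce from the Poincar\'e--Lelong formula. The constructions paste together copies of the cyclic cover $z\mapsto z^n$, taken along the axis of one generator. Discs which overlap in the projective line, and so prevent the group from being discontinuous, are placed on different sheets of this cover. This is a non-Archimedean form of the grafting of Maskit \cite{Maskit} and Goldman \cite{Goldman}, carried out in the manner of Harbater's patching \cite{Harbater}; compare also \cite{ABBR}. The plan of first improving the generators and then pasting is that of \cite{GKM}.

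\smallskip
It follows that every finitely generated non-elementary subgroup of $\PGL_2(\Cp)$, for example $\PSL_2(\ZZ[1/p])$, is a monodromy group. We also obtain a complement to Faltings' work \cite{Faltings}, by which bounded representations give semistable bundles on Mumford curves: we find all irreducible representations in $\SL_2$ which give an unstable bundle on some curve. Finally, we prove that each Mumford curve of genus at least two carries infinitely many projective structures with a global developing map.

\medskip
Throughout, $K$ is an algebraically closed field of characteristic zero, complete for a non-trivial non-Archimedean absolute value, for instance $K=\Cp$. Curves are viewed as analytic spaces in the sense of \cite{Berkovich}, and the radii of discs lie in $|K^\times|$.

\section{Projective structures}

\subsection{Developing maps}

We use the following facts from \cite{Mumford}, \cite{GvdP} and \cite[\S4.4]{Berkovich}. A smooth connected projective curve $X$ of genus $g\ge2$ is a Mumford curve if and only if it is locally isomorphic to $\PP$. Its topological universal cover is then the domain of discontinuity $\Omega\subset\PP$ of a Schottky group $\Gamma\cong F_g$, and all lifts to $\Omega$ of automorphisms of $X$ are M\"obius transformations. If $N\subset\PGL_2(K)$ contains $\Gamma$ with finite index, then $\Omega/N$ is called a \emph{Mumford orbifold}.

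\begin{Def}
A \emph{projective structure} on $\Omega/N$ is an \'etale analytic map $f\colon\Omega\to\PP$ such that
\[
f(\gamma x)=\rho(\gamma)f(x)\qquad(\gamma\in N)
\]
for a homomorphism $\rho\colon N\to\PGL_2(K)$. We call $f$ the \emph{developing map} and $\rho$ the \emph{monodromy}. Maps which differ by a M\"obius transformation of the target define the same structure.
\end{Def}

The Schwarzian derivative of $f$ is an invariant holomorphic quadratic differential $Q(z)\,dz^2$. Thus we are dealing with the equations $y''+\frac12Qy=0$ for which the quotient of two independent solutions extends to all of $\Omega$. The case $Q=0$ is the uniformising structure.

A representation of an abstract group $N$ will be called a \emph{monodromy of Mumford type} if it is the monodromy of a projective structure for some embedding of $N$ in $\PGL_2(K)$ as above. For $N=F_g$ this means a projective structure on a Mumford curve of genus $g$.

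\subsection{Elementary groups}

The space $\HH=\PP\setminus\PP(K)$ is an $\mathbb{R}$-tree on which $\PGL_2(K)$ acts by isometries. The \emph{directions} at a point $y$ are the connected components of $\PP\setminus\{y\}$. Traces always refer to lifts to $\SL_2(K)$. An element $\gamma$ is \emph{hyperbolic} if $|\tr\gamma|>1$. It then translates along its \emph{axis}, the closed arc joining its two fixed points, and all its other orbits are infinite. The remaining elements have fixed points in $\HH$.

\begin{Def}
A subgroup of $\PGL_2(K)$, or a representation with this image, is \emph{elementary} if it has a finite orbit in the analytic space $\PP$.
\end{Def}

A group containing a hyperbolic element $\gamma$ is therefore elementary if and only if it preserves a non-empty set of fixed points of $\gamma$. We shall also need Serre's lemma \cite[I.6.5]{Serre}, which holds equally for $\mathbb{R}$-trees: if finitely many isometries and their pairwise products have fixed points, then they have a common one. In particular, a finitely generated non-elementary group contains a hyperbolic element.

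\begin{Lemma}\label{coset}
If $H\subset\PGL_2(K)$ is finitely generated and $\langle x,H\rangle$ is non-elementary, then the coset $xH$ contains a hyperbolic element.
\end{Lemma}

\begin{proof}
Suppose not. If $H$ contains no hyperbolic element either, then $\langle x,H\rangle$ has a fixed point by Serre's lemma. Otherwise we may assume that $\diag(\mu,\mu^{-1})\in H$ with $|\mu|>1$. Every $(y_{ij})\in xH$ satisfies $|y_{11}\mu^k+y_{22}\mu^{-k}|\le1$ for all $k\in\ZZ$, whence $y_{11}=y_{22}=0$. So $\langle x,H\rangle$ preserves $\{0,\infty\}$.
\end{proof}

\begin{Lemma}\label{trace}
Let $b$ be hyperbolic with axis $L$, and let $a\in\PGL_2(K)$. Then $L\cap aL=\emptyset$ if and only if $|\tr b|^2<|\tr[a,b]|$.
\end{Lemma}

\begin{proof}
Let $b=\diag(\mu,\mu^{-1})$ and $a=(a_{ij})\in\SL_2(K)$. The arc $aL$ misses $L$ if and only if $a(0),a(\infty)\in K^\times$ and $|a(\infty)/a(0)-1|<1$. This says that $|a_{12}a_{21}|>1$. Now use $\tr[a,b]=2-a_{12}a_{21}(\mu-\mu^{-1})^2$ and $|\mu-\mu^{-1}|=|\tr b|>1$.
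\end{proof}

\subsection{The degree of an equivariant map}\label{degreesection}

In this subsection $X$ is any smooth connected projective curve. Let $\tilde X$ be its topological universal cover, with deck group $\Gamma$. Let $f\colon\tilde X\to\PP$ be a non-constant analytic map, equivariant for $\rho\colon\Gamma\to\PGL_2(K)$. As $\Gamma$ is free, we can lift $\rho$ to $\SL_2(K)$, and $f^*\mathcal{O}(1)$ descends to a line bundle $\LL_f$ on $X$. The differential of $f$ is a non-zero map $T_X\to\LL_f^{\otimes2}$. Hence
\begin{equation}\label{etale}
\deg\LL_f\ge1-\operatorname{genus}(X),\quad\text{with equality if and only if $f$ is \'etale.}
\end{equation}

Choose a non-zero meromorphic section $s$ of $\LL_f$ and a skeleton $\Sigma\subset X$, with preimage $\tilde\Sigma\subset\tilde X$. The vertices of $\Sigma$ are points of type~2, and their complement in $X$ consists of open discs and of one open annulus for each edge.

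After subdividing $\Sigma$, we may assume the following for each edge $e$ of $\tilde\Sigma$. The section $s$ has no zeros or poles on the annulus of $e$, and in suitable coordinates on this annulus and on $\PP$,
\begin{equation}\label{monomial}
f(t)=t^{n_e}(1+\varepsilon(t)),\qquad |\varepsilon|<1,\quad n_e\ge1.
\end{equation}
Indeed, $f$ takes each value in $\PP(K)$ only finitely often on a compact set. So it has no poles on a sufficiently thin annulus adjacent to a given point of type~2 of $\tilde\Sigma$, or around a given point of type~3. Subtract the constant term of its Laurent series. After shrinking the annulus, the result has no zeros, and is thus dominated by a single non-constant monomial. As $\Sigma$ is compact, finitely many such annuli suffice.

By \eqref{monomial}, $f$ maps $e$ bijectively onto a segment of $\HH$ and multiplies lengths by $n_e$. A half-edge $h$ of $e$ at a vertex $x$ therefore determines a direction at $f(x)$, which we call the \emph{direction of $h$}. We put $n_h=n_e$.

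\begin{Thm}[Degree formula]\label{degree}
There are integers $m_x\ge0$, indexed by the vertices of $\Sigma$, such that
\[
\deg\LL_f=\sum_x m_x-\sum_e n_e,
\]
where $e$ runs through the edges of $\Sigma$, and such that
\begin{equation}\label{local}
m_x\ge n_{h_1}+\dots+n_{h_k}
\end{equation}
whenever $h_1,\dots,h_k$ are distinct half-edges at $x$ with the same direction.
\end{Thm}

\begin{proof}
We use the Poincar\'e--Lelong formula in the following form \cite[Proposition~3.3.15]{Thuillier}, \cite{BPR}. For a non-zero meromorphic function $\varphi$ on $\tilde X$, the outgoing slopes of $\log|\varphi|$ along $\tilde\Sigma$ at a vertex $x$ add up to $\deg_x\dv\varphi$. Here $\deg_x$ is the degree of the part of a divisor which retracts to $x$.

Fix a coordinate $z$ on $\PP$, and let $\sigma$ be the standard section of $\mathcal{O}(1)$ vanishing at $\infty$. Write $s=\varphi\cdot f^*\sigma$ on $\tilde X$, and define on $\tilde\Sigma$ the function
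\[
\Phi=\log|\varphi|-\tfrac12\log(\diam\circ f),
\]
where $\diam y$ is the diameter of $y\in\HH$ with respect to $z$. Replacing $f$ by $(af+b)/(cf+d)$ with $ad-bc=1$ divides $\varphi$ by $cf+d$ and $\diam\circ f$ by $|cf+d|^2$. So $\Phi$ is independent of the coordinate and descends to $\Sigma$. It is continuous, and the coordinates in \eqref{monomial} show that it is affine on each edge. Consequently its outgoing slopes, summed over all vertices of $\Sigma$, give zero.

Lift a vertex $x$ to $\tilde\Sigma$. Choose $z$ so that $f(x)$ is the Gauss point and $\infty$ does not lie in the direction of any half-edge at $x$. Put $m_x=\deg_xf^*[\infty]$. Along a half-edge $h$ at $x$, the function $\log(\diam\circ f)$ has slope $-n_h$. Since $\dv\varphi=\dv s-f^*[\infty]$, the slopes of $\Phi$ at $x$ add up to
\[
\deg_x\dv s-m_x+\tfrac12\sum_{h\text{ at }x}n_h .
\]
Summation over $x$ gives the formula for $\deg\LL_f$.

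Now let $c\in K$ lie in the direction of $h_1$. The slope of $\log|f-c|$ along $h$ is $-n_h$ if $h$ has this direction, and zero otherwise. These slopes add up to $\deg_xf^*[c]-m_x\ge-m_x$, which proves \eqref{local}.
\end{proof}

\begin{Cor}\label{necessary}
If $\deg\LL_f<0$, then $\rho$ is non-elementary.
\end{Cor}

\begin{proof}
Suppose that $P\subset\PP$ is a finite orbit. Let $w_h$ be the proportion of the points of $P$ which lie in the direction of the half-edge $h$. It depends only on the image of $h$ in $\Sigma$. The directions of the two halves $h,\bar h$ of an edge together cover $\PP$, so $w_h+w_{\bar h}\ge1$. Distinct directions at one point are disjoint, so \eqref{local} gives $m_x\ge\sum_{h\text{ at }x}w_hn_h$. Hence $\sum m_x\ge\sum n_e$, that is, $\deg\LL_f\ge0$.
\end{proof}

For bounded representations and Mumford curves, this is contained in the semistability theorem of Faltings \cite{Faltings}; see also \cite{vdPR}.

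\section{The monodromy locus}

\subsection{Pasting cyclic covers}

Let
\[
N=\langle b\rangle*\langle a_2\rangle*\dots*\langle a_g\rangle*G_1*\dots*G_r
\]
be a free product of $g\ge2$ infinite cyclic groups and $r\ge0$ finite groups, and let $N$ act on $\PP$ through a representation $\rho$. The next criterion compares each factor with $b$ only. It imposes nothing on the relative position of the other factors.

\begin{Prop}\label{pasting}
Assume that
\begin{enumerate}
\item $\rho(b)$ is hyperbolic, with axis $L$;
\item $L\cap a_iL=\emptyset$ for $i=2,\dots,g$;
\item for each $j$ there is an open disc $B_j\supset L$ such that the discs $\gamma B_j$, $\gamma\in G_j$, are pairwise disjoint.
\end{enumerate}
Then $\rho$ is a monodromy of Mumford type, and this for infinitely many non-conjugate embeddings of $N$.
\end{Prop}

\begin{proof}
We may assume that $\rho(b)z=\lambda z$. The components of $\PP\setminus L$ are the discs $\{|z-c|<|c|\}$, which we call \emph{residue discs}.

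\smallskip
\emph{The annuli.} Let $R_i^\pm$ be the residue disc containing $a_i^{\pm1}L$. Then
\[
A_i^+=R_i^+\cap a_iR_i^-\qquad\text{and}\qquad A_i^-=a_i^{-1}A_i^+=R_i^-\cap a_i^{-1}R_i^+
\]
are open annuli, whose skeleta are the bridges from $L$ to $a_iL$ and to $a_i^{-1}L$. Let $R_j$ be the residue disc containing $\PP\setminus B_j$, and put
\[
A_j=R_j\cap B_j,\qquad V_j=\bigcap_{\gamma\in G_j}\gamma R_j .
\]
By (3), $V_j$ is the complement of $|G_j|$ disjoint closed discs, and it contains the disjoint open annuli $\gamma A_j$. We have obtained a list of $2g-2+r$ pairs $A\subset R$, in each of which $R\setminus A$ is a closed disc. The same residue disc may appear several times in the list.

\smallskip
\emph{The sheets.} Choose an integer $n\ge2g-2+r$ with $|n|=1$, and $q\in K$ with $q^n=\lambda$. Under $z\mapsto z^n$, the preimage of a residue disc consists of $n$ residue discs, each mapped isomorphically. They lie in $n$ different orbits of $q^{\ZZ}$, because $|q|\ne1$. Hence we can choose lifts $\tilde A\subset\tilde R$ of our pairs, one after the other, so that the discs $\tilde R$ lie in pairwise different orbits. Put
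\[
U=\Gm\setminus\bigcup_{(A,R)}\ \bigcup_{k\in\ZZ}q^k(\tilde R\setminus\tilde A).
\]
This is a connected open subset of $\PP$, on which we let $b$ act as $z\mapsto qz$. It contains the pairwise disjoint annuli $q^k\tilde A$.

\smallskip
\emph{The pasting.} On the disjoint union of $N\times_{\langle b\rangle}U$ and the spaces $N\times_{G_j}V_j$, define an \'etale $\rho$-equivariant map $f$ to $\PP$ by
\[
f[\nu,z]=\rho(\nu)(z^n)\quad(z\in U),\qquad f[\nu,v]=\rho(\nu)v\quad(v\in V_j).
\]
For all $\nu\in N$, identify $[\nu,\tilde A_i^+]$ with $[\nu a_i,\tilde A_i^-]$, and $[\nu,\tilde A_j]$ with $[\nu,A_j]\subset[\nu,V_j]$. In each case $f$ maps both annuli isomorphically onto the same annulus of $\PP$, and we use the identification compatible with $f$. Call the resulting space $\tilde X$. Each end of a pasted annulus has a limit point in exactly one of the two pieces which share the annulus. Therefore $\tilde X$ is Hausdorff. It carries an action of $N$ and an \'etale $\rho$-equivariant map $f\colon\tilde X\to\PP$.

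The incidence graph of the pieces has vertex set $N/\langle b\rangle\sqcup\coprod_jN/G_j$, and one free orbit of edges for each $i$ and each $j$. It is the Bass--Serre tree of the given decomposition of $N$, with the $a_i$ as stable letters. In particular, $N$ acts faithfully. The pieces are connected open subsets of $\PP$, hence simply connected, and adjacent pieces have connected intersection. So $\tilde X$ is connected and simply connected.

\smallskip
\emph{The quotient.} The kernel $\Gamma$ of the projection $N\to G_1\times\dots\times G_r$ is free of finite rank at least two and contains $b$. The map $\tilde X\to X=\tilde X/\Gamma$ is a topological covering, and $X$ is pasted in the same way from finitely many copies of $U/q^{\ZZ}$ and of the $V_j$. Cutting every annulus along an interior circle divides $X$ into finitely many compact sets. Thus $X$ is a compact Hausdorff curve which is locally isomorphic to $\PP$. It is proper, hence projective, and so a Mumford curve. Therefore $\tilde X\cong\Omega$. The elements of $N$ lift automorphisms of $X$, so they act on $\Omega$ by M\"obius transformations, and $f$ is the required developing map.

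In this embedding of $N$, the element $b$ has translation length $|\log|\lambda||/n$. Different $n$ thus give non-conjugate embeddings.
\end{proof}

\subsection{Genus at least three}

\begin{Lemma}\label{basis}
Let $N=F_g*G_1*\dots*G_r$ with $g\ge3$ and finite groups $G_j$. Let $\rho\colon N\to\PGL_2(K)$ be non-elementary and injective on each $G_j$. Then $N$ has a decomposition which satisfies the assumptions of Proposition~\ref{pasting}.
\end{Lemma}

\begin{proof}
Let $x_1,\dots,x_g$ be a basis of $F_g$, and let $N_i$ be generated by all $G_j$ and all $x_k$ with $k\ne i$. Replacing $x_i$ by an element of $N_ix_iN_i$ gives another free decomposition of the same kind. We let $N$ act on $\PP$ through $\rho$.

\smallskip
We first make $\rho(N_1)$ non-elementary. By Lemma~\ref{coset} we may assume that $\rho(x_2)$ is hyperbolic, with fixed points $\xi,\xi'$. If $\rho(N_3)$ is non-elementary, we exchange $x_1$ and $x_3$. Otherwise, up to exchanging $\xi$ and $\xi'$, there are three cases. In each of them we use that $N=\langle x_3,N_3\rangle$ has no finite orbit.
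\begin{itemize}
\item $N_3$ fixes $\xi$ and $\xi'$. Then $x_3$ fixes neither point and does not preserve the pair.
\item $N_3$ preserves the pair, and some $y\in N_3$ exchanges the two points. Then $x_3$ does not preserve the pair. If it fixes one of the points, replace it by $yx_3$, which fixes neither.
\item $N_3$ fixes $\xi$ but not $\xi'$. Then $x_3$ moves $\xi$, and the orbit $N_3\xi'$ is infinite. Replace $x_3$ by $x_3v$, with $v\in N_3$ such that $x_3v\xi'\notin\{\xi,\xi'\}$.
\end{itemize}
Now $x_3$ preserves no non-empty subset of $\{\xi,\xi'\}$. So $\rho\langle x_2,x_3\rangle$ is non-elementary, and with it $\rho(N_1)$.

\smallskip
If $\rho(x_i)=1$ for some $i\ge2$, multiply $x_i$ by one of the other generators of $N_1$ with non-trivial image. This does not change $N_1$. Then all elements of the finite set
\[
S=\{x_2,\dots,x_g\}\cup\bigcup_j(G_j\setminus\{1\})
\]
act non-trivially. By Lemma~\ref{coset} we may also assume that $\rho(x_1)$ is hyperbolic. Let $Z\subset\PP(K)$ be the finite set of all fixed points of the elements of $S\cup\{x_1\}$.

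Choose $\eta\in N_1$ with hyperbolic image. By Neumann's lemma, a group with only infinite orbits can move any finite set off any other one. After conjugating $\eta$ in $N_1$, its fixed points therefore lie outside $Z$. A sufficiently small open disc $B$ around its attracting point satisfies $sB\cap B=\emptyset$ for all $s\in S$. For large $k$, both fixed points of $b=\eta^kx_1\eta^{-k}$ lie in $B$, and hence so does its axis. We take this $b$, together with $a_i=x_i$ and $B_j=B$.
\end{proof}

\begin{Thm}[RET for projective structures]\label{RET}
Let $g\ge3$. A representation $\rho\colon F_g\to\PGL_2(K)$ is the monodromy of a projective structure on a Mumford curve of genus $g$ if and only if it is non-elementary.

More generally, a representation of $F_g*G_1*\dots*G_r$ which is injective on each of the finite groups $G_j$ is a monodromy of Mumford type if and only if it is non-elementary.
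\end{Thm}

\begin{proof}
Given a developing map, pass to a Schottky subgroup of finite index. By \eqref{etale} and Corollary~\ref{necessary}, the restriction of $\rho$ to this subgroup is non-elementary, and so is $\rho$. The converse follows from Lemma~\ref{basis} and Proposition~\ref{pasting}.
\end{proof}

\subsection{Genus two}

For two generators the degree formula gives more than Corollary~\ref{necessary}. We call $\rho$ a \emph{Schottky representation} if it is an isomorphism onto a Schottky group.

\begin{Prop}\label{ranktwo}
In the situation of Section~\ref{degreesection}, assume that $\Gamma$ has rank two and that $\deg\LL_f<0$. Then $\rho$ is a Schottky representation, or $\Gamma$ has a basis $a,b$ such that $\rho(b)$ is hyperbolic and its axis $L$ satisfies $L\cap\rho(a)L=\emptyset$.
\end{Prop}

\begin{proof}
By \eqref{local}, deleting a vertex of valency one together with its edge does not increase $\sum m_x-\sum n_e$. So this number is still negative on the core of $\Sigma$, which we denote again by $\Sigma$. The core is a theta graph, a dumbbell or a figure eight. Its \emph{branch vertices}, those of valency at least three, divide it into \emph{arcs}.

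Call an arc \emph{folded} if the two half-edges at one of its interior vertices have the same direction. For an arc $\alpha$, let $n_\alpha=0$ if $\alpha$ is folded, and let $n_\alpha=\min_{e\subset\alpha}n_e$ otherwise. We claim that
\[
\sum_{x\text{ interior to }\alpha}m_x-\sum_{e\subset\alpha}n_e\ge-n_\alpha .
\]
If $\alpha$ is folded at $x_0$, assign each edge to its endpoint nearer to $x_0$ along the arc. If not, choose an edge $e_0$ at which the minimum is attained, and assign each other edge to its endpoint nearer to $e_0$. In both cases the claim follows from \eqref{local}. Hence
\begin{equation}\label{branch}
\sum_{x\text{ branch vertex}}m_x<\sum_\alpha n_\alpha .
\end{equation}
Moreover, \eqref{local} remains true for ends of arcs at a branch vertex, with the weights $n_\alpha$. This has three consequences.

\smallskip
\emph{No arc is folded.} After removing any one arc, we can assign the others to distinct incident branch vertices. So $n_\alpha=0$ would contradict \eqref{branch}.

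\smallskip
\emph{Ends of two different arcs at a vertex $x$ have different directions.} Otherwise $m_x$ is at least the sum of their weights. The third arc, if there is one, is incident with the other branch vertex, and again \eqref{branch} fails.

\smallskip
\emph{At most one loop has two ends with the same direction.} Suppose that two loops, with weights $n_1,n_2$, have this property. For the figure eight we get $m_x\ge2\max(n_1,n_2)\ge n_1+n_2$. For a dumbbell whose bridge has weight $n_3$, the vertex $x_i$ of the $i$-th loop satisfies $m_{x_i}\ge\max(2n_i,n_3)\ge n_i+n_3/2$. Both contradict \eqref{branch}.

\smallskip
A locally injective map between trees is injective. So if no loop has two ends with the same direction, $f$ embeds $\tilde\Sigma$ equivariantly in $\HH$. Cut $\Sigma$ at two points of type~2 so as to obtain a tree, and lift this tree to $f(\tilde\Sigma)$. Its four ends bound four disjoint closed discs, which are paired by a basis of $\Gamma$. Thus $\rho$ is a Schottky representation.

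In the remaining case, let $\alpha$ be the loop whose ends have the same direction. Base $\Gamma$ at the branch vertex of the other loop. Let $b$ run once through that other loop, and let $a$ run once through $\alpha$, crossing the bridge forth and back if there is one. Let $\tilde L\subset\tilde\Sigma$ be the line translated by $b$. The subtree spanned by the disjoint lines $\tilde L$ and $a\tilde L$ contains only one lift of $\alpha$. So $f$ is locally injective on this subtree, and hence injective. It follows that $\rho(b)$ translates along $f(\tilde L)$, and that this line is disjoint from $\rho(a)f(\tilde L)$. Disjoint lines in a tree have no common end, so the two axes are disjoint.
\end{proof}

\begin{Thm}[RET in genus two]\label{genustwo}
A representation $\rho\colon F_2\to\PGL_2(K)$ is the monodromy of a projective structure on a Mumford curve of genus two if and only if it is a Schottky representation or $F_2$ has a basis $a,b$ with
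\[
1<|\tr\rho(b)|^2<|\tr[\rho(a),\rho(b)]| .
\]
\end{Thm}

\begin{proof}
Necessity follows from \eqref{etale}, Proposition~\ref{ranktwo} and Lemma~\ref{trace}. A Schottky representation is the monodromy of a uniformising structure. In the second case, apply Lemma~\ref{trace} and Proposition~\ref{pasting}.
\end{proof}

\begin{Rem}
{\rm In particular, the commutator must be hyperbolic, and so Theorem~\ref{RET} is false for $g=2$. For example, let
\[
\rho(b)=\diag(\mu,\mu^{-1}),\qquad\rho(a)=\begin{pmatrix}1+c&c\\1&1\end{pmatrix},\qquad|\mu|>1,\quad c\ne0 .
\]
This representation is always non-elementary. It is a monodromy of Mumford type if $|c|>1$, and it is not if $|c|\le|\mu|^{-2}$. For orbifolds, we have no complete criterion when the genus is at most two, or when finite groups are amalgamated along non-trivial subgroups.}
\end{Rem}

\section{Realisation of groups, bundles and curves}

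\subsection{Monodromy groups}

\begin{Cor}
Let $H\subset\PGL_2(K)$ be generated by $d$ elements, and let $g\ge\max(d,3)$. Then $H$ is the monodromy group of a projective structure on a Mumford curve of genus $g$ if and only if it is non-elementary. In this case there are infinitely many non-isomorphic such curves.
\end{Cor}

\begin{proof}
Apply Theorem~\ref{RET} to a surjection $F_g\to H$. As $n$ grows in the proof of Proposition~\ref{pasting}, the length of the shortest cycle in the skeleton tends to zero.
\end{proof}

For instance, the dense subgroup $\PSL_2(\ZZ[1/p])$ of $\PSL_2(\mathbb{Q}_p)$ occurs in genus three. More generally, let $H\subset\PSL_2(\mathbb{C})$ be finitely generated and Zariski dense, and suppose that some trace is not an algebraic integer. For a suitable prime $p$, the field generated by the matrix entries embeds in $\Cp$ so that this trace has absolute value greater than one. Then $H$ becomes non-elementary, and is a monodromy group on a $p$-adic Mumford curve. All closed orientable surface groups of genus at least two arise in this way.

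\subsection{Unstable flat bundles}

Let $X$ be a smooth connected projective curve, with an identification of its topological fundamental group with $F_g$. A representation $\rho\colon F_g\to\SL_2(K)$ defines the bundle $E_\rho=(\tilde X\times K^2)/F_g$ of degree zero. The following is the analogue of \cite[Theorem~11.3.3]{GKM}.

\begin{Thm}\label{bundles}
For $g\ge2$ and an irreducible $\rho\colon F_g\to\SL_2(K)$, the following are equivalent.
\begin{enumerate}
\item The projectivisation of $\rho$ is a monodromy of Mumford type.
\item On some Mumford curve of genus $g$, the bundle $E_\rho$ has a line subbundle of degree $g-1$.
\item On some curve $X$ as above, of any genus, $E_\rho$ is not semistable.
\end{enumerate}
In particular, for $g\ge3$ the bundle $E_\rho$ is semistable on all Mumford curves of genus $g$, for all identifications, if and only if $\rho$ is elementary.
\end{Thm}

\begin{proof}
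The line subbundles of $E_\rho$ are the bundles $\LL_f^{-1}$ for equivariant maps $f\colon\tilde X\to\PP$. These maps are non-constant, as $\rho$ is irreducible. So (1) implies (2) by \eqref{etale}, and (2) implies (3). If (3) holds, then $\deg\LL_f<0$ for some $f$. For $g\ge3$ we obtain (1) from Corollary~\ref{necessary} and Theorem~\ref{RET}, and for $g=2$ from Propositions~\ref{ranktwo} and~\ref{pasting}.
\end{proof}

\subsection{A prescribed Mumford curve}

So far the monodromy was given and the curve was constructed. We now fix the curve. The map $z\mapsto z^n$ is then only an approximate developing map, and has to be corrected.

\begin{Thm}\label{fixed}
Let $X=\Omega/\Gamma$ be a Mumford curve of genus $g\ge2$. There is an element $\gamma_1\in\Gamma\setminus\{1\}$ with the following property. For every integer $n\ge1$ with $|n|=1$, the curve $X$ has a projective structure whose monodromy multiplies the translation length of $\gamma_1$ by $n$. In particular, $X$ has infinitely many projective structures.
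\end{Thm}

\begin{proof}
By \cite[I.4]{GvdP}, there are a basis $\gamma_1,\dots,\gamma_g$ of $\Gamma$ and open discs $B_i^\pm$, whose associated closed discs $\bar B_i^\pm$ are pairwise disjoint, such that $\gamma_i$ maps $\PP\setminus B_i^-$ onto $\bar B_i^+$ and $\PP\setminus\bar B_i^-$ onto $B_i^+$. We may assume that $\gamma_1z=qz$. Let $j,k$ run through the indices $(i,\pm)$ with $i\ge2$. Then
\[
\bar B_j=\{|z-c_j|\le|r_j|\},\qquad\delta_j:=r_j/c_j,\quad|\delta_j|<1,
\]
and the discs $q^m\bar B_j$ are pairwise disjoint. We take $c_i^\pm=\gamma_i^{\pm1}(\infty)$, and scale the $r_i^\pm$ so that $\gamma_i$ is given by $t_i^+=1/t_i^-$ in the coordinates $t_j=(z-c_j)/r_j$. Fix $\theta<1$ with
\[
|\delta_j|\le\theta\qquad\text{and}\qquad\frac{|q^mr_k|}{|q^mc_k-c_j|}\le\theta\quad\text{for }(k,m)\ne(j,0).
\]
This is possible, as each quotient is less than one, and is at most $|\delta_k|$ for almost all $m$. Norms $\|\cdot\|$ refer to the algebra $K\langle t,t^{-1}\rangle$ of the unit circle.

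\smallskip
\emph{A family of \'etale maps.} Let $u=(u_j)$ with $u_j\in t^{-1}K\langle t^{-1}\rangle$ and $\|u_j\|\le\theta$. Let $W$ be the complement in $\Gm$ of all $q^mB_j$, fix $z_0\in W(K)$, and put
\[
P_j(z)=1+n\delta_ju_j(t_j),\qquad f(z)=z^n\prod_j\prod_{m\in\ZZ}\frac{P_j(q^{-m}z)}{P_j(q^{-m}z_0)} .
\]
The function $P_j$ is analytic outside $B_j$, including at $0$ and $\infty$, and satisfies $|P_j-1|<1$ there. So the product converges on $W$, and telescoping gives $f(qz)=\lambda f(z)$ with $|\lambda|=|q|^n$. For $|t_j|\ge1$ we have $|u_j'(t_j)|\le\theta|t_j|^{-2}$ and $|z/c_j|\le|t_j|$, whence $|zP_j'/P_j|\le\theta$. Thus $|zf'/f-n|\le\theta$, and $f$ is \'etale on $W$.

\smallskip
\emph{The map near a disc.} Call an element of $K\langle t,t^{-1}\rangle$ which depends on parameters \emph{small} if its norm is at most $\theta$ and it is $\theta$-Lipschitz in the parameters. On the circle $|t_j|=1$ we have, with $t=t_j$ and a constant $C_j\ne0$,
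\[
f=C_j(1+\delta_jt)^n\bigl(1+n\delta_ju_j(t)\bigr)Q_j(t),\qquad Q_j=\prod_{(k,m)\ne(j,0)}\frac{P_k(q^{-m}z)}{P_k(q^{-m}c_j)} .
\]
For one factor of $Q_j$, write $c=q^mc_k$, $r=q^mr_k$ and $d=|c-c_j|$. The function $u_k((z-c)/r)$ is bounded by $\|u_k\|\,|r|/d$ on the disc $|z-c_j|<d$. By the Schwarz lemma, on $\bar B_j$,
\[
\frac{|P_k(q^{-m}z)-P_k(q^{-m}c_j)|}{|\delta_j|}\le\|u_k\|\cdot\frac{|r|}{d}\cdot\frac{|r|\,|c_j|}{|c|\,d}\le\theta\|u_k\| .
\]
Here the last fraction is at most $|r|/d$ if $|c_j|\le|c|$, and equals $|\delta_k|$ otherwise. The difference on the left is linear in $u_k$. Since all denominators in $Q_j$ have absolute value one and are $1$-Lipschitz in $u$, it follows that $(Q_j-1)/\delta_j$ is small. Hence
\[
F_j(t):=\frac{f/C_j-1}{n\delta_j}=t+u_j(t)+\text{small}.
\]

\smallskip
\emph{Equivariance.} For each $i\ge2$, take as a further parameter a polynomial $M_i=m_0+m_1t+m_2t^2$ with $\|M_i\|\le\theta$. Let $\mu_i$ be the M\"obius transformation $s\mapsto(m_0+(1+m_1)s)/(1-m_2s)$. Expanding the geometric series, we find
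\[
\mu_i(F_i^-(t))=t+u_i^-(t)+M_i(t)+\text{small},\qquad\frac1{F_i^+(1/t)}=t-t^2u_i^+(1/t)+\text{small}.
\]
The equations $\mu_i(F_i^-(t))=1/F_i^+(1/t)$ therefore take the form
\[
u_i^-(t)+M_i(t)+t^2u_i^+(1/t)=\text{small}\qquad(i=2,\dots,g).
\]
The three terms on the left are the parts of a Laurent series in degrees $\le-1$, from $0$ to $2$, and $\ge3$. So the left hand sides identify the parameter space isometrically with the closed ball of radius $\theta$ in $K\langle t,t^{-1}\rangle^{g-1}$. The right hand sides define a contraction of this ball, and Banach's fixed point theorem provides a solution.

For this solution, $f\circ\gamma_i=\rho_i\circ f$ on the circle $|t_i^-|=1$, with M\"obius transformations $\rho_i$. Define $\rho(\gamma_i)=\rho_i$ for $i\ge2$, and $\rho(\gamma_1)z=\lambda z$. The translates of $W$, indexed by $\Gamma/\langle\gamma_1\rangle$, form an admissible covering of $\Omega$ and meet only along translates of these circles. So $f$ extends to an \'etale $\rho$-equivariant map on $\Omega$. As $|\lambda|=|q|^n$, it has the asserted property.
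\end{proof}

\end{document}
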